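\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\newcommand{\uk}{\underline{k}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Su}{\mathrm{S}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\fib}{fib}

\title{Spoke topological Hochschild homology for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

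\begin{document}
\begin{abstract}
Let $G$ be a finite group and $p$ a prime. We prove B\"okstedt periodicity for the tensor of $\underline{\mathbb F}_p$ with the unreduced suspension of $G$: it is a perfect module over a twisted polynomial algebra with one orbit of degree two classes for each generator of $G$. We compute it for all cyclic and dihedral groups. It splits by weight, as it does for groups of prime order, exactly when the Sylow $p$-subgroups of $G$ are cyclic or dihedral. The method also yields a new proof of the Segal conjecture for all finite $p$-groups.
\end{abstract}
\maketitle

\section{Introduction}
Put $k=\mathbb F_p$. B\"okstedt periodicity says that $\pi_*\THH(k)=k[\mu]$ with $|\mu|=2$ \cite{Bok}. For a finite group $G$, the unreduced suspension $\Su G$ is an equivariant substitute for the circle. Tensoring it with the Eilenberg--MacLane spectrum of the constant Mackey functor gives \emph{spoke topological Hochschild homology}
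\[ T_G=\uk\otimes_{N_e^Gk}\uk . \]
For $G=C_2$ this is Real topological Hochschild homology, computed in \cite{DMPR}. Angelini-Knoll and Zou \cite{AKZ} treated all groups of prime order. Their periodicity theorem amounts to a cofiber sequence
\begin{equation}\label{eq:AKZ}
\Sigma^\lambda\uk[G\cdot\mu]\longrightarrow\uk[G\cdot\mu]\longrightarrow T_G,
\end{equation}
where $\uk[G\cdot\mu]=\uk\otimes N_e^G\bS[S^2]$ and $\lambda$ is a faithful rotation representation. Thus $T_G$ has two cells over a twisted polynomial algebra. We show that finitely many cells suffice for every finite group.

\begin{thm}[B\"okstedt periodicity for finite groups]\label{thm:main}
Let $G$ be a finite group and $g_1,\dots,g_r\in G$. The loops formed by the spokes $1$ and $g_i$ determine an algebra map
\[ \uk[G\cdot\mu_1,\dots,G\cdot\mu_r]\longrightarrow T_G . \]
It makes $T_G$ a perfect module if and only if the $g_i$ generate $G$.

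If $G$ is a $p$-group and $g_1,\dots,g_d$ is a minimal generating set, then on $G$-geometric fixed points this module is free of rank $2^dp^{\binom d2}$. The degrees of a basis have generating function
\[ (1+t)^d\prod_{i=0}^{d-1}\bigl(1+(p^i-1)t\bigr). \]
\end{thm}

We deduce this from a regularity theorem for the Loday construction $L(X)=X\odot\uk$. For free $X$, these are the rings underlying covering homology \cite{BCD,BDS}.

\begin{thm}\label{thm:reg}
Let a finite group $G$ act freely on a finite connected graph $\Gamma$. Then $\uk$ is a perfect $L(\Gamma)$-module. If $G$ is a $p$-group, so is every $L(\Gamma)$-module whose homotopy Mackey functors are finite and almost all zero.
\end{thm}
\noindent Section~\ref{sec:per} reduces both theorems to a calculation for elementary abelian groups, which occupies Section~\ref{sec:hopf}.

\medskip
One would like an explicit splitting as well. Say that a $\uk$-module \emph{splits by weight} if it is a sum $\bigoplus_{w\ge0}M_w$ of perfect $\uk$-modules with $\pi_*^eM_w$ concentrated in degree $2w$. The sequence \eqref{eq:AKZ} gives such a splitting. The next theorem determines exactly how far this extends.

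\begin{thm}\label{thm:split}
\leavevmode
\begin{enumerate}
\item Let $G\subset O(2)$ be a finite rotation group, or a dihedral group generated by reflections $s,s'$. Let $\lambda$ be the standard representation, and put respectively
\[ A_\lambda=\uk[G\cdot\mu],\qquad
A_\lambda=\uk\otimes N_{\langle s\rangle}^G\bS[S^{1+\sigma}]\otimes N_{\langle s'\rangle}^G\bS[S^{1+\sigma}]. \]
There is a cofiber sequence of $A_\lambda$-modules $\Sigma^\lambda A_\lambda\xrightarrow{\theta}A_\lambda\to T_G$, with $\theta$ as in Construction~\ref{con:theta}.
\item For any finite group $G$, the $\uk$-module $T_G$ splits by weight if and only if the Sylow $p$-subgroups of $G$ are cyclic or dihedral.
\end{enumerate}
\end{thm}
\noindent The proof is in Section~\ref{sec:split}. Part (1) contains \eqref{eq:AKZ}. Its main input, a rank two freeness statement on geometric fixed points, is due to Levy \cite[Theorem~C]{Lev}. That statement is also the closest predecessor of Theorem~\ref{thm:reg}. The list of $p$-groups in (2) appears in \cite[Theorem~B]{Lev} as the answer to a different question, about Thom spectra.

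\medskip
Descent has been used to prove the Segal conjecture for $C_2$ by Hahn--Wilson \cite{HW21}, and for $C_p$ in \cite{AKZ} and by Nikolaus \cite{Nik1}. With Theorem~\ref{thm:reg}, the descent of Nikolaus works for all $p$-groups. In Section~\ref{sec:segal} we obtain a new proof of the following known result \cite{BR}; see \cite{Nik2} for its extension to arbitrary bounded below spectra.

\begin{thm}\label{thm:segal}
If $G$ is a finite $p$-group and $m\ge1$, then $N_e^G(k^{\otimes m})$ is Borel complete.
\end{thm}

\begin{cor}[Carlsson \cite{Car}]
For a finite $p$-group $G$, the $p$-completed $G$-sphere spectrum is Borel complete.
\end{cor}
\begin{proof}
The fiber $I$ of $\bS\to N_e^Gk$ is connective. Each Postnikov truncation of $\bS/p$ is a finite extension of shifts of simple Mackey functors, and these are $N_e^Gk$-modules (Section~\ref{sec:per}). Tensoring such a truncation with the tower $\{I^{\otimes m}\}$ therefore gives a pro-zero tower. Hence $\lim_m I^{\otimes m}/p=0$, and $\bS^\wedge_p\simeq\Tot N_e^G(k^{\otimes\bullet+1})$ is a limit of Borel complete spectra.
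\end{proof}
\noindent The Ext calculation of Adams--Gunawardena--Miller \cite{AGM} is not used.

\subsection{Outlook}
Theorem~\ref{thm:split} does not exclude coarser splittings, and we leave the following open.
\begin{quest}
Is $T_G$ a direct sum of perfect $\uk$-modules for every finite group $G$?
\end{quest}

\subsection{Conventions}
\begin{itemize}
\item Equivariant spectra are genuine, $\Phi^H$ denotes geometric fixed points, and $\odot$ is the tensor of a $G$-space with a $G$-commutative ring spectrum.
\item A module over a $G$-ring $Q$ is \emph{perfect} if it lies in the thick subcategory generated by the $G/H_+\otimes Q$. It has \emph{finite type} if it is bounded below and each $\pi_j^H$ is finite.
\item Graphs are finite one-dimensional $G$-CW complexes. Dihedral groups have order at least four and include $C_2^2$.
\item $\rho$ and $\sigma$ are the real regular and sign representations, and $\bS[X]$ is the free $\mathbb E_1$-algebra on $X$.
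\item $Q[G\cdot\mu_1,\dots,G\cdot\mu_r]=Q\otimes N_e^G(\bS[S^2]^{\otimes r})$. As a $Q$-module it has one summand $\Ind_H^G\Sigma^{2j\rho_H}Q$ for each orbit of monomials of polynomial degree $j|H|$ with stabilizer $H$ \cite[\S2.4]{HHR}. The summands with $H=G$ are the monomials in the norms $\Nm(\mu_i)$.
\end{itemize}

\section{Spoke topological Hochschild homology}
\begin{defn}
For a $G$-space $X$ put $L(X)=X\odot\uk$, and let $T_G=L(\Su G)$. The two poles give maps $\eta_L,\eta_R\colon\uk\to T_G$. We regard $T_G$ as a $\uk$-algebra through $\eta_L$.
\end{defn}

The functor $L$ commutes with restriction, sends pushouts to relative tensor products, and satisfies $L(G\times_HY)=N_H^GL(Y)$. If $X$ is free and $K$ is normal, the geometric diagonal \cite{BDS} is an equivalence of commutative $G/K$-rings
\begin{equation}\label{eq:diag}
L(X/K)\simeq\Phi^KL(X).
\end{equation}

\begin{con}[cf.~\cite{HW22,AKZ}]
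Let $Y$ be a pointed $G$-space. The assembly map $Y_+\otimes\uk\to L(Y)$ restricts to the summand $Y\otimes\uk$. On $Y\otimes\bS$ it is canonically null, since $Y\odot\bS=\bS$. The element $p\in\pi_0^G\fib(\bS\to\uk)$ therefore gives a map
\[ \beta_Y\colon\Sigma^\infty\Sigma Y\longrightarrow L(Y), \]
natural in $Y$.
\end{con}

For $Y=S^1$ the underlying class is B\"okstedt's generator. Thus for a pointed connected graph $Y$ we have a natural isomorphism
\begin{equation}\label{eq:sym}
\pi_*^eL(Y)\cong\Sym H_1(Y;k),
\end{equation}
with generators in degree two.

\begin{lem}\label{lem:edge}
Let $X'$ be obtained from a connected $G$-space $X$ by attaching a free orbit of edges. Then $L(X')\simeq L(X)[G\cdot\mu]$ as $\mathbb E_1$-algebras over $L(X)$. The augmentation comes from a retraction $X'\to X$, and it makes $L(X)$ a perfect $L(X')$-module.
\end{lem}
\begin{proof}
A path in $X$ between the ends of one new edge lets us replace the edges by loops. So $L(X')=L(X)\otimes_{N_e^Gk}N_e^G\THH(k)$, and $\THH(k)\simeq k\otimes\bS[S^2]$ as augmented $\mathbb E_1$-algebras over $k$. The $\bS[S^2]$-module $\bS$ has two cells. Its norm therefore has a finite filtration whose quotients are $\bS[G\cdot\mu]$ tensored with finite $G$-spectra \cite[\S A.3]{HHR}.
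\end{proof}

In particular, for $H\le G$,
\begin{equation}\label{eq:res}
\Res_HT_G\simeq T_H[H\cdot\mu_1,\dots,H\cdot\mu_{[G:H]-1}].
\end{equation}

Now let $\Gamma$ be the Cayley graph of $g_1,\dots,g_r$, and let $\overline\Gamma$ be the result of collapsing its vertices to one point. Put $R=L(\Gamma)$ and $A=L(\overline\Gamma)=\uk\otimes_{N_e^Gk}R$. Then
\begin{equation}\label{eq:base}
A\simeq\uk[G\cdot\mu_1,\dots,G\cdot\mu_r],\qquad T_G\simeq A\otimes_R\uk .
\end{equation}
This defines the map in Theorem~\ref{thm:main}. On $\pi_*^e$ it is $\Sym$ of the boundary map $C_1(\Gamma;k)\to\widetilde H_0(G;k)$.

\section{B\"okstedt periodicity for spoke THH}\label{sec:per}
Until the proofs of the theorems, $G$ is a $p$-group, $\Gamma$ is a connected free $G$-graph, and $R=L(\Gamma)$. By \eqref{eq:diag} and \eqref{eq:sym}, each $\pi_*\Phi^HR$ is a polynomial ring over $k$ on finitely many classes of degree two. Isotropy separation shows that $R$ is connective, that each $\pi_j^HR$ is a finite $p$-group, and that $\underline\pi_0R$ is a quotient of the Burnside Mackey functor.

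Let $B_H$ be the Mackey functor with value $k$ at the conjugates of $H$ and zero elsewhere. These are the simple $p$-torsion Mackey functors for a $p$-group \cite{TW}. They are $\uk$-modules, so they are exactly the simple $\underline\pi_0R$-modules.

\begin{lem}\label{lem:cells}
An $R$-module $M$ of finite type has a cell structure in which the number of cells $\Sigma^jG/H_+\otimes R$ is
\[ \dim_k[M,\Sigma^jB_H]_R=\dim_k\pi_j^G(M\otimes_RB_H). \]
\end{lem}
\begin{proof}
The largest semisimple quotient of $\underline\pi_0(G/H_+\otimes R)$ is $B_H$. Map a sum of cells to $M$ so as to induce an isomorphism on the largest semisimple quotient of the bottom homotopy Mackey functor. This map is onto in the bottom degree, and passing to its cofiber does not change $[-,\Sigma^jB_H]_R$ for higher $j$. Iterating gives the first count. The two groups in the statement are dual, because $B_H$ is its own Brown--Comenetz dual.
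\end{proof}

\begin{lem}\label{lem:indep}
Whether $\uk$ is perfect over $L(\Gamma)$ is independent of $\Gamma$.
\end{lem}
\begin{proof}
Any two connected free graphs lie in a third. So it suffices to compare $R$ with $R'=R[G\cdot\mu]$, using the maps $R\to R'\to R$ of Lemma~\ref{lem:edge}. If $\uk$ is perfect over $R$, it is perfect over $R'$ because $R$ is. Conversely, the $R$-module $\uk$ is a retract of $R\otimes_{R'}\uk$.
\end{proof}

For $C_p$ acting on the circle $S(\lambda)$ by rotation, $L(S(\lambda))$ is $\THH(k)$ with its usual genuine structure (see \cite{DMPSW}). Hesselholt--Madsen \cite[\S5]{HM} show that
\begin{equation}\label{eq:HM}
\pi_*^{C_p}\THH(k)=\mathbb Z/p^2[\hat\mu],
\end{equation}
where $\hat\mu$ has degree two and restricts to $\mu$.

\begin{con}\label{con:U}
Let $g\in G$ have order $p$, and let $\lambda_g$ be the character of $\langle g\rangle$ sending $g$ to $e^{2\pi i/p}$. The invariant framing of the circle gives a stable equivariant map $S^1\to S(\lambda_g)_+$ representing its fundamental class. Consider the cofiber sequence $S^{\lambda_g}\to\Sigma S(\lambda_g)_+\to S^1$. Since $\pi_1^{C_p}\THH(k)=0$, the fundamental class lifts to an element of $\pi_{2-\lambda_g}^{\langle g\rangle}\THH(k)$ whose underlying class is a unit.

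A path in $\Gamma$ from a vertex to its $g$-translate defines a $\langle g\rangle$-map $S(\lambda_g)\to\Gamma$. Push our element into $R$ along this map and take its norm. We obtain
\[ U_g\in\pi^G_{\Ind_{\langle g\rangle}^G(2-\lambda_g)}R . \]
If $g$ is central and $g\notin K$, then $K$ acts freely on $G/\langle g\rangle$. In that case $\Res_KU_g$ is a product of norms of underlying units, so it is a unit.
\end{con}

\begin{prop}\label{prop:simple}
Assume Theorem~\ref{thm:reg} for $p$-groups of order less than $|G|$. Then $B_H$ is a perfect $R$-module for every $H\ne e$.
\end{prop}
\begin{proof}
If $H$ is a proper subgroup of a $p$-group $K$, then $N_KH\ne H$. By the double coset formula, $B_H$ is therefore induced from the corresponding simple functor for $N_GH$. This settles the case where $H$ is not normal.

If $H$ is normal, it contains a central subgroup $Z=\langle g\rangle$ of order $p$. Let $\mathcal F$ be the family of subgroups not containing $Z$. The functor $\Phi^Z$ identifies modules over $\widetilde E\mathcal F\otimes R$ with $G/Z$-equivariant modules over $\Phi^ZR\simeq L(\Gamma/Z)$ \cite[II.9]{LMS}, and it takes $B_H$ to $B_{H/Z}$. By hypothesis, $B_H$ lies in the thick subcategory generated by the modules $\widetilde E\mathcal F\otimes R\otimes G/K_+$.

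The cofiber $R/U_g$ is perfect and restricts to zero on $\mathcal F$, so $\widetilde E\mathcal F\otimes R/U_g\simeq R/U_g$. Tensoring with it shows that $B_H/U_g$ is perfect. Finally, the source of
\[ U_g\colon S^{\Ind_Z^G(2-\lambda_g)}\otimes B_H\longrightarrow B_H \]
has $K$-geometric fixed points $\Sigma^{2[G:K]}\Phi^KB_H$ for $K\supseteq Z$, and zero otherwise. It is $2$-connective, so this map is null. Thus $B_H$ is a retract of $B_H/U_g$.
\end{proof}

The last step of the next proof uses the notation of Appendix~\ref{app} and Proposition~\ref{prop:onto}, whose proof is independent of this section.

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
If $G_p$ is a Sylow $p$-subgroup, then $\uk$ is a retract of $(G/G_p)_+\otimes\uk$. Induction preserves perfect modules, so we may assume that $G$ is a $p$-group. We induct on $|G|$. For the trivial group, use a Koszul resolution and \eqref{eq:sym}.

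By Proposition~\ref{prop:simple}, all $B_H$ with $H\ne e$ are perfect. Since $B_e$ occurs exactly once as a composition factor of $\uk$, both assertions of the theorem are equivalent to the perfectness of $B_e$. By Lemma~\ref{lem:indep} we are free to choose $\Gamma$.

If $G=C_p$, take $\Gamma=S(\lambda)$. By \eqref{eq:HM} the perfect module $R/\hat\mu$ is a Mackey functor containing $B_e$ exactly once, and we are done. Assume from now on that $|G|>p$.

\emph{Step 1: reduction to elementary abelian groups.}
For $H\ne e$ the module $\uk\otimes_RB_H$ is bounded, as $B_H$ is perfect. So the cell structure of Lemma~\ref{lem:cells} on $\uk$ has finitely many non-free cells. It induces a cell structure on the left $\uk$-module
\[ E=\uk\otimes_R\uk . \]
The underlying spectrum of $E$ is bounded, by the case of the trivial group. Choose $m$ above its top degree and above the dimensions of the non-free cells. Let $C=E/E^{(m)}$ be the quotient by the $m$-skeleton. Then $C$ has only free cells, and its underlying homotopy is a single finite $kG$-module $W$ in degree $m+1$. Consequently
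\[ [C,\Sigma^jB_e]^H_{\uk}=\mathrm{Ext}_{kH}^{j-m-1}(W,k)\qquad(H\le G). \]
For $H=G$ and $j>m+1$ this counts the $j$-cells of $\uk$. It therefore suffices to prove that $W$ is projective.

For a proper subgroup $H$, the module $\Res_HC$ is perfect by induction. The displayed groups then vanish for large $j$, so $W$ is projective over $kH$. Chouinard's theorem \cite{Cho} says that projectivity is detected on elementary abelian subgroups. We are left with $G=C_p^n$, $n\ge2$, and we take $\Gamma$ to be the Cayley graph of a basis.

\emph{Step 2: elementary abelian groups.}
Put $u=\prod_{g\ne1}U_g$. A nontrivial complex character of $G$ takes the value $e^{2\pi i/p}$ on $p^{n-1}$ elements, and the value $1$ on $p^{n-1}-1$ nonidentity elements. Hence $u\in\pi^G_{|V|-V}R$, where $V$ is the reduced complex regular representation. Its underlying class is a unit. Lemma~\ref{lem:loc} applies to $E^{(m)}$, and $\Phi^GC=0$, so there is a cofiber sequence
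\begin{equation}\label{eq:tail}
\Phi^GE[u^{-1}]\longrightarrow E^\varphi\longrightarrow C^\varphi .
\end{equation}

The ring $P=\pi_*\Phi^GR[u^{-1}]$ is obtained by inverting one element in a polynomial ring on $n$ generators. Since $\uk$ has finitely many fixed cells, $\cO=\pi_*\Phi^G\uk[u^{-1}]$ is finite over $P$. It is projective by Lemma~\ref{lem:flat}. The first map of \eqref{eq:tail} thus induces
\[ \eta_L\cdot\eta_R\colon\cO\otimes_P\cO\longrightarrow\pi_*E^\varphi, \]
whose source is a projective left $\cO$-module. This map is onto by Proposition~\ref{prop:onto}. Its kernel $\pi_{*+1}C^\varphi$ is therefore torsion-free over $k[x_1,\dots,x_n]$.

On the other hand, $W$ is projective on the kernel of each nonzero character $\chi$. By the Gysin sequence, $x_\chi$ acts invertibly on $\widehat H^*(G;W)$. So $\pi_*C^\varphi$ is, up to regrading, the $2$-periodic group $\widehat H^*(G;W)$, whose dimensions are bounded. Since $n\ge2$, a torsion-free module with bounded dimensions is zero. Thus $\widehat H^*(G;W)=0$, and $W$ is projective.
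\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the $g_i$ generate, apply Theorem~\ref{thm:reg} and \eqref{eq:base}. Conversely, if $T_G$ is perfect over $A$, then $\Sym\widetilde H_0(G;k)$ is finite over $\Sym C_1(\Gamma;k)$. The boundary map is then onto, so $\Gamma$ is connected.

For a minimal generating set of a $p$-group, $\pi_*\Phi^GR=k[z_1,\dots,z_d]$ with $|z_i|=2$. By Theorem~\ref{thm:reg} and Lemma~\ref{lem:CM},
\begin{equation}\label{eq:free}
\Phi^G\uk\text{ is a finite free }\Phi^GR\text{-module}.
\end{equation}
A basis is counted by $(1-t^2)^d$ times the series \eqref{eq:series}. Now extend scalars to $\Phi^GA$.
\end{proof}

\section{The Hopf algebroid}\label{sec:hopf}
Here $G=C_p^n$, $\Gamma$ is the Cayley graph of a basis, and $T=T_G$. We study the two units of $T$ and of $E=\uk\otimes_R\uk=\uk\otimes_AT$. All objects in this section are regarded as $k$-modules with Borel $G$-action.

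Recall from \cite[I.4]{Jan} that the cohomology of the additive group scheme is
\[ \cH=H^*(\mathbb G_a;k)=\begin{cases}\Lambda(h_0,h_1,\dots)\otimes k[b_1,b_2,\dots]&p\text{ odd},\\ k[h_0,h_1,\dots]&p=2.\end{cases} \]
The classes $h_j$ and $b_j$ have weight $p^j$ and cohomological degrees $1$ and $2$. The subalgebra $\cH_n$ on $h_0,\dots,h_{n-1},b_1,\dots,b_n$ restricts isomorphically to the cohomology of the Frobenius kernel $\alpha_{p^n}$. We place a class of weight $w$ and cohomological degree $s$ in degree $2w-s$.

Let $\tau_j,\xi_j\in\pi_*(k\otimes k)$ be Milnor's generators \cite{Mil}. Up to sign conventions, the two units of $(k\otimes k)^{hG}$ are related by
\begin{equation}\label{eq:milnor}
\eta_R(y_\chi)=y_\chi+\sum_{j\ge0}x_\chi^{p^j}\tau_j,\qquad
\eta_R(x_\chi)=x_\chi+\sum_{j\ge1}x_\chi^{p^j}\xi_j .
\end{equation}
For $p=2$ we write $\tau_j$ for the generator of degree $2^{j+1}-1$. The first formula then holds, and the second formula and all $b_j,\xi_j$ are to be omitted.

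Filter $T$ and $A$ by $\Fil^w=\tau_{\ge2w}$. We apply $(-)^\varphi$ to graded objects one weight at a time.

\begin{lem}\label{lem:gr}
The algebra $k\otimes k$ has a complete multiplicative filtration with $\pi_*\gr(k\otimes k)=\cH$, whose spectral sequence degenerates. The map $\eta_L\cdot\eta_R\colon k\otimes k\to T$ refines to an equivariant map of filtered algebras, which induces an isomorphism
\[ \cO\otimes\cH_n\xrightarrow{\ \cong\ }\pi_*(\gr T)^\varphi . \]
\end{lem}
\begin{proof}
For a nonempty finite set $Y$, \eqref{eq:sym} identifies $\pi_*L(\Su Y)$ with the translation invariant polynomials in variables $v_y$, $y\in Y$. Give $[q]=\{0,\dots,q\}$ the trivial action, and consider
\[ \Tot\tau_{\ge2w}L(\Su[\bullet])\longrightarrow\Tot\tau_{\ge2w}L(\Su(G\sqcup[\bullet])). \]
The coaugmented cosimplicial set $G\to G\sqcup[\bullet]$ is split after forgetting the action, so the target is $\Fil^wT$. For $w=0$ the source is the totalization of the Amitsur complex of $k\otimes k\to k$. That map has $1$-connective fiber, so the totalization is $k\otimes k$. This defines the filtration and the filtered map.

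On associated graded objects we get the map of standard cochain complexes
\begin{equation}\label{eq:cochains}
C^*(\mathbb G_a;k)\longrightarrow C^*(\mathbb G_a;k[v_g:g\in G]),
\end{equation}
where $\mathbb G_a$ translates all variables simultaneously. In weight $w$, both normalized complexes lie in cohomological degrees at most $w$. In particular $\Fil^w(k\otimes k)$ is $w$-connective. The spectral sequence degenerates because $\cH$ and $\pi_*(k\otimes k)$ have the same Poincar\'e series.

For a permutation module $M$, let $\Br M$ be the quotient of $M^G$ by transfers from proper subgroups. The natural map $\cO\otimes\Br M\to\pi_*M^\varphi$ is an isomorphism, as one checks on orbits. The terms of \eqref{eq:cochains} are permutation modules, and $\Br k[v_g]=k[\nu]$ with $\nu=\prod_gv_g$. Modulo transfers,
\[ \prod_g(v_g+v)\equiv\nu+v^{p^n}. \]
So $k[\nu]$ is the ring of functions on $\mathbb G_a/\alpha_{p^n}$. By Shapiro's lemma, $\Br$ of \eqref{eq:cochains} induces the restriction $\cH\to H^*(\alpha_{p^n};k)$. Choose cocycle representatives for $\cH_n$. They give a map from $\cH_n$ to the target of \eqref{eq:cochains} which is a quasi-isomorphism after $\Br$. It is therefore an equivalence after $(-)^\varphi$.
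\end{proof}

\begin{prop}\label{prop:onto}
The ring $\pi_*E^\varphi$ is generated by $\eta_L(\cO)$ and $\eta_R(\cO)$.
\end{prop}
\begin{proof}
Give $E=k\otimes_AT$ the tensor product filtration. The map $\gr A\to\gr T$ is $\Sym$ of a surjection with kernel $H_1(\Gamma;k)$. So $\gr^wE$ is $\Lambda^wH_1(\Gamma;k)$, placed in degree $3w$. Since $\Fil^wE$ is $2w$-connective, the filtration is finite.

We first show that $\cO\otimes\cH_n\to\pi_*(\gr E)^\varphi$ is onto. Each weight of $\gr A$ is a permutation module, and $\pi_*(\gr A)^\varphi=\cO[\nu_1,\dots,\nu_n]$ with $\nu_i=\prod_gg\mu_i$. The normalized bar construction is finite in each weight. Moreover, $(-)^\varphi$ satisfies the K\"unneth formula over $k^\varphi$ when one factor is a permutation module. Hence
\[ (\gr E)^\varphi\simeq(\gr T)^\varphi/(\nu_1,\dots,\nu_n), \]
where the right side is an iterated cofiber.

The homotopy of the left side is finitely generated over $\cO$, since $\Lambda^*H_1(\Gamma;k)$ is finite. For any module $X$, the group $\pi_*X/\nu_i\pi_*X$ embeds in $\pi_*(X/\nu_i)$. Remove the $\nu_i$ one at a time and apply Nakayama's lemma for the weight grading. We find that $\pi_*(\gr T)^\varphi=\cO\otimes\cH_n$ is finite over $k[x_1,\dots,x_n,\epsilon^{-1}][\nu_1,\dots,\nu_n]$. Both rings have dimension $2n$, so Lemma~\ref{lem:flat} shows that the $\nu_i$ form a regular sequence. The surjectivity follows.

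Choose lifts $\tilde h_j,\tilde b_j\in\pi_*\Fil^{p^j}(k\otimes k)$. They generate the dual Steenrod algebra, so they agree with $\tau_j,\xi_j$ up to units and decomposables. By what we just proved, an element of filtration $w$ in $\pi_*E^\varphi$ is an $\cO$-linear combination of monomials of weight at least $w$ in
\begin{equation}\label{eq:gens}
\tilde h_0,\dots,\tilde h_{n-1},\tilde b_1,\dots,\tilde b_n .
\end{equation}
Let $J$ be the ideal of elements of positive filtration, let $\mathfrak n$ be the nilradical of $\cO$, and put $\overline J=J/(J^2+\mathfrak nJ)$. For reasons of weight, $\tilde h_j$ and $\tilde b_j$ vanish in $\overline J$ when $j>n$. So does $\tilde h_n$ when $p=2$. For odd $p$, the image of $\tilde h_n$ is a multiple of $\tilde b_n$. The coefficient has odd degree and hence lies in $\mathfrak n$, so $\tilde h_n$ again vanishes. Thus \eqref{eq:milnor} becomes
\[ \eta_R(y_i)-y_i=\sum_{j=0}^{n-1}x_i^{p^j}\tau_j,\qquad
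\eta_R(x_i)-x_i=\sum_{j=1}^{n}x_i^{p^j}\xi_j\qquad\text{in }\overline J. \]
The Moore determinant $\det(x_i^{p^j})_{1\le i\le n,\,0\le j<n}$ is a product of nonzero linear forms over $k$. It and its $p$th power are units of $\cO$. So the differences $\eta_R(y_i)-y_i$ and $\eta_R(x_i)-x_i$ span the same submodule as \eqref{eq:gens}, which is all of $\overline J$. Since $J$ and $\mathfrak n$ are nilpotent, these differences generate $\pi_*E^\varphi$ as an $\cO$-algebra.
\end{proof}

\section{Splitting by weight}\label{sec:split}
\begin{con}\label{con:theta}
Let $G\subset O(2)$ be as in Theorem~\ref{thm:split}(1), and let $Y$ be $S(\lambda)$ with one free orbit collapsed to a point. In the two cases,
\[ Y=G_+\wedge S^1,\qquad Y=(G_+\wedge_{\langle s\rangle}S^\sigma)\vee(G_+\wedge_{\langle s'\rangle}S^\sigma). \]
By \cite{DMPR}, $L(S^\sigma)$ is the free $\mathbb E_1$-algebra over $\uk$ on a class of degree $1+\sigma$. Its homotopy in that degree is $k$, so we may take the class to be $\beta_{S^\sigma}$. Hence $L(Y)\simeq A_\lambda$, and $\beta_Y$ is the inclusion of the polynomial generators. From the Puppe sequence
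\[ Y\longrightarrow\Su G\longrightarrow S^\lambda\xrightarrow{\ \partial\ }\Sigma Y\longrightarrow\Sigma\Su G \]
we obtain $\theta=\beta_Y\partial\in\pi_\lambda^GA_\lambda$. Its underlying class is the nonzero element $[S(\lambda)]\in H_1(Y;k)$. By naturality of $\beta$, it maps to zero in $T_G$.
\end{con}

\begin{proof}[Proof of Theorem~\ref{thm:split}(1)]
Put $R_\lambda=L(S(\lambda))$, so that $T_G=A_\lambda\otimes_{R_\lambda}\uk$. We claim that for each $p$-subgroup $H$, the module $\Phi^H\fib(R_\lambda\to\uk)$ is free over $\Phi^HR_\lambda$ on one class of degree $\dim\lambda^H$.

For trivial $H$ this is B\"okstedt's theorem. For $H$ generated by a reflection it follows from the description of $L(S^\sigma)$. The remaining cases are Levy's calculation \cite{Lev}, which we recover as follows. If $H$ consists of rotations, then $\pi_*\Phi^HR_\lambda$ is polynomial on one class of degree two. If $H$ is dihedral, then $\Phi^HR_\lambda=\Phi^{C_2}\uk\otimes_k\Phi^{C_2}\uk$ has polynomial homotopy on two classes of degree one. Any free $H$-graph maps to $S(\lambda)$, so $\pi_*\Phi^H\uk$ is finite over these rings by Theorem~\ref{thm:reg}. By Lemma~\ref{lem:CM} and \eqref{eq:series}, it is free on $1$ and a class of degree one. This proves the claim.

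Let $X=\Sigma^{-\lambda}\fib(A_\lambda\to T_G)$. For a $p$-subgroup $H$, the module $\Phi^HX$ is free over $\Phi^HA_\lambda$ on a class of degree zero. For other subgroups both are zero. In particular $X$ is connective. A nullhomotopy of $\theta$ in $T_G$ gives $x\in\pi_0^GX$, and $x$ is nonzero in $\pi_0^eX=k$.

Suppose that $x$ vanished in $\pi_0\Phi^HX$ for a $p$-subgroup $H$. Then $\Res_Hx$ would be a sum of transfers from proper subgroups. Its underlying class would be divisible by $p$, because $H$ acts trivially on $\pi_0^eX$. This is impossible, so $x\colon A_\lambda\to X$ is an equivalence on all geometric fixed points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}(2)]
There are only finitely many maps from a perfect $\uk$-module to one of finite type. So modules of finite type are endofinite, and they decompose uniquely as sums of indecomposables \cite{KR}. In particular, splitting by weight passes to retracts of such modules.

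By \eqref{eq:res}, if $T_G$ splits by weight then so does $T_H$ for each $H\le G$. Conversely, if $T_{G_p}$ splits by weight, then so does $\Ind_{G_p}^G\Res_{G_p}T_G$, and hence its retract $T_G$. For cyclic and dihedral groups, grade $A_\lambda$ by polynomial degree. The class $\theta$ is homogeneous of weight one and acts injectively on $\pi_*^e$, so its cofiber splits by weight. This proves sufficiency.

For necessity we use standard facts about $p$-groups \cite[Ch.~III]{Hup}. For odd $p$, a noncyclic $p$-group contains $C_p^2$. A $2$-group containing none of $C_2^3$, $C_4\times C_2$, $Q_8$ is cyclic or dihedral. Indeed, if it is not cyclic, it contains a self-centralizing $C_2^2$. It then has maximal class, and the semidihedral and quaternion groups contain $Q_8$. So suppose that $G$ is one of these four groups and that $T_G=\bigoplus M_w$ splits by weight.

By \eqref{eq:res} and the formula $\Phi^HT_H=\Phi^H\uk\otimes_k\Phi^H\uk$, each $\Phi^HT_G$ is free over $\Phi^H\uk$. Its summands are also free, since $\pi_*\Phi^H\uk$ is a connected graded $k$-algebra.

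\emph{The groups $C_p^2$ with $p$ odd, and $C_2^3$.}
Put $M=\bigoplus_{w\le p}M_w$. Its underlying object is $\tau_{\le2p}T_G$. Lemmas~\ref{lem:loc} and~\ref{lem:gr} give
\[ \pi_*\Phi^GM[u^{-1}]\cong\cO\otimes\pi_*(k\otimes k)/\Fil^{p+1}. \]
The right side has basis $1,\tau_0,\xi_1,\tau_1$, with $\tau_0^2$ in place of $\xi_1$ if $p=2$. Thus $\Phi^GM$ is connective and free of rank four, and the image of $1$ spans its $\pi_0$. It follows that $\pi_1\Phi^GM$ has dimension at most three modulo the image of $\eta_L$.

By \eqref{eq:milnor}, the coefficients of $\tau_0$ and $\tau_1$ in $\eta_R(y_\chi/x_\chi)$ are $1$ and $x_\chi^{p-1}$. These classes come from $\pi_1\Phi^GM$, so the vectors $(1,x_\chi^{p-1})$ span at most three dimensions over $k$. For $C_2^3$ they span four. For $C_p^2$ the $p+1\ge4$ vectors indexed by lines of characters are independent. To see this, suppose that $\sum r_\chi=0$ and $\sum r_\chi x_\chi^{p-1}=0$. Evaluating at a nonzero element of $\ker\psi$ gives $r_\psi=0$. In both cases we have a contradiction.

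\emph{The groups $C_4\times C_2$ and $Q_8$.}
All subgroups $K$ are normal. We use the modular fixed points of Balmer--Gallauer \cite{BG}, in the form \cite{Fuh}
\[ \Psi^KM=\uk\otimes_{\Phi^K\uk}\Phi^KM . \]
Here $\Phi^K\uk\to\uk$ is the zeroth Postnikov truncation of $G/K$-spectra. This functor preserves perfect modules. If $\Phi^HM$ is free and $H\supseteq K$, then $\Phi^{H/K}\Psi^KM$ is free of the same rank.

Let $M$ be a perfect summand of $T_G$ or of a restriction of $T_G$. If $[H:K]=2$ and the underlying spectrum of $\Phi^KM$ is zero, then Lemma~\ref{lem:loc} for $H/K$ gives $\Phi^{H/K}\Psi^KM[u^{-1}]=0$. By freeness, $\Phi^HM=0$. In particular a nonzero such $M$ has nonzero underlying spectrum. Uniqueness of decompositions now shows that, for proper $K$, the module $\Res_KM_2$ agrees with the weight two part of the splitting given by \eqref{eq:res} and part (1).

For $K\ne e$, that splitting gives the following basis of $\pi_*^e\Psi^KT_G$. Take the monomials in norms of generators, and a second copy of them shifted by one in both weight and degree. A norm $\Nm(\mu)$ has weight $|K|$ and degree two. For $K=C_2^2$, the two norms from reflection subgroups have weight two and degree one. Therefore
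\[ \pi_*^e\Psi^KM_2=\begin{cases}
\pi_2^e\Psi^KT_G,\text{ of dimension four},&K=C_2,\\
0,&K=C_4,\\
\text{a plane in }\pi_1^e\Psi^KT_G,&K=C_2^2.\end{cases} \]
Both groups contain $C_4$, so the previous paragraph gives $\Phi^GM_2=0$.

A perfect module whose geometric fixed points vanish at all nontrivial subgroups is a retract of a finite complex of free cells. If its underlying homotopy lies in one degree, that homotopy is a free module over the group ring.

For $G=C_4\times C_2$ and $K=C_2^2$, the plane above is therefore free over $k[G/K]$. But $\pi_1\Phi^KT_G$ is spanned by the two images of $\pi_1\Phi^K\uk\subset H^*(K;k)[\epsilon^{-1}]$, on which the abelian group $G$ acts trivially. This is a contradiction.

For $G=Q_8$ with center $Z$, the module $\pi_2^e\Psi^ZT_G$ is free of rank one over $k[G/Z]$. Truncating the right-hand factor gives a map
\[ \Psi^ZT_G=\uk\otimes_{N_e^{G/Z}k}\Phi^Z\uk\longrightarrow T_{G/Z}. \]
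It has a nonequivariant section, because a $Z$-map $G\to Z$ factors $k^{\otimes G/Z}\to\Phi^Z\uk$ through $k$. So $\pi_2^eT_{G/Z}$ is a cyclic module. But it is the augmentation ideal of $k[C_2^2]$, which needs two generators.
\end{proof}

\section{Descent and the Segal conjecture}\label{sec:segal}
Let $G$ be a nontrivial $p$-group and $\mathcal P$ its family of proper subgroups. Put $\cK(X)=F(\widetilde E\mathcal P,X)^G$. This functor preserves limits, kills spectra induced from proper subgroups, and takes $\Sigma^{\rho}$ to $\Sigma$. It takes $Q$-modules to $\Phi^GQ$-modules.

For $G=C_p$, the cosimplicial ring in the next proof and the use of Frobenius powers of the diagonal ideal are those of \cite{Nik1}, where the latter is credited to Ogus.

\begin{prop}\label{prop:K}
We have $\cK(N_e^Gk)=0$.
\end{prop}
\begin{proof}
Let $R=L(\Gamma)$ for the Cayley graph of a minimal generating set, of size $d\ge1$. Write $P=\pi_*\Phi^GR=k[z_1,\dots,z_d]$. Since $\uk$ is perfect over $R$,
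\[ \cK(R)\otimes_{\Phi^GR}\Phi^G\uk\simeq\cK(\uk). \]
By \eqref{eq:free}, $\cK(R)$ is a summand of $\cK(\uk)$. So its homotopy vanishes in positive degrees.

Let $R^\bullet$ be the Amitsur complex of $N_e^Gk\to R$. Geometric fixed points show that this map has $1$-connective fiber. Hence $\cK(N_e^Gk)=\Tot\cK(R^\bullet)$. The groups $C^\bullet=\pi_*\cK(R^\bullet)$ form a cosimplicial module over $\pi_*\Phi^GR^\bullet=P^{\otimes\bullet+1}$.

For each vertex map $R\to R^q$, Lemma~\ref{lem:edge} gives $R^q\simeq R[G\cdot\mu_1,\dots,G\cdot\mu_{qd}]$, augmented by the multiplication $R^q\to R$. The classes $w_i=\Phi^G\Nm(\mu_i)$ generate the kernel of $P^{\otimes q+1}\to P$. The monomial summands of $R^q$ have connectivity tending to infinity, so their sum is also their product. Therefore
\[ C^q=C^0[[w_1,\dots,w_{qd}]], \]
with power series formed degreewise.

Put $P_r=k[z_1^{p^r},\dots,z_d^{p^r}]$ and $C_r^q=C^q/(w_1^{p^r},\dots,w_{qd}^{p^r})$. Then $C_r^\bullet$ is a cosimplicial module over the Amitsur complex of $P_r\to P$. The displayed formula, for each vertex, says that it is a descent datum. By faithfully flat descent its cohomology is a single $P_r$-module $D_r$, in cosimplicial degree zero, with $P\otimes_{P_r}D_r\cong C^0$.

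A basis of $P$ over $P_r$ contains an element of degree $2d(p^r-1)$. So $D_r$ vanishes above degree $-2d(p^r-1)$. In each internal degree, $C_r^\bullet$ is thus acyclic for large $r$. The transition maps are onto, so $C^\bullet=\lim_rC_r^\bullet$ is acyclic. The Bousfield--Kan spectral sequence has zero $E_2$-page, and the totalization vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:segal}]
For $e\ne H\le G$ we have $\Res_HN_e^G(k^{\otimes m})\simeq N_e^Hk\otimes N_e^HY$, where $Y$ is a connective wedge of spheres with finitely many in each dimension. This is a product of spectra $\Sigma^{j\rho_H}N_e^Hk$ and of spectra induced from proper subgroups. By Proposition~\ref{prop:K}, the functor $\cK$ for $H$ kills it.

Put $X=F(\widetilde EG,N_e^G(k^{\otimes m}))$, whose underlying spectrum is zero. If $X$ restricts to zero on all proper subgroups of $H$, then $X^H$ is the value of $\cK$ just considered. By induction on $H$, we get $X=0$.
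\end{proof}

\appendix
\section{The geometric fixed points of $\uk$}\label{app}
Let $G=C_p^n$ with $n\ge1$. For a character $\chi\colon G\to k$, let $y_\chi\in H^1(G;k)$ be its class and $x_\chi$ its Bockstein. We write $y_i,x_i$ for the classes of a basis of characters. Put
\[ \epsilon=\prod_{\chi\ne0}x_\chi,\qquad\cO=H^{-*}(G;k)[\epsilon^{-1}],\qquad M^\varphi=\Phi^GF(EG_+,M). \]
For a $\uk$-module $M$ we have $\pi_*M^\varphi=\pi_*M^{hG}[\epsilon^{-1}]$. In particular $\pi_*\uk^\varphi=\cO$.

Holler and Kriz \cite{HK17,HK20} show that $\pi_*\Phi^G\uk$ maps isomorphically onto the subring $\cO_n^+\subset\cO$ generated by the classes $a_\chi=y_\chi/x_\chi$ and $c_\chi=1/x_\chi$. Its Poincar\'e series is
\begin{equation}\label{eq:series}
\prod_{i=0}^{n-1}\frac{1+(p^i-1)t}{1-t}.
\end{equation}
For any $p$-group with Frattini quotient $C_p^n$, the ring $\pi_*\Phi^G\uk$ is again $\cO_n^+$. If $G$ is not a $p$-group, it is zero \cite[\S3]{Kri}.

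\begin{lem}\label{lem:loc}
Let $V$ be the reduced complex regular representation of $G=C_p^n$, and let $u\in\pi^G_{|V|-V}\uk$ have a unit as its underlying class. Then $\Phi^GM[u^{-1}]\to M^\varphi$ is an equivalence for every perfect $\uk$-module $M$.
\end{lem}
\begin{proof}
Both sides vanish on modules induced from proper subgroups, so we may take $M=\uk$. The cofiber $D$ of $\uk\to F(EG_+,\uk)$ has zero underlying spectrum and homotopy in negative degrees. In $S^{mV}\otimes D$ we may therefore replace $S^{mV}$ by its non-free part, which has codimension at least $m$. So $S^{mV-m|V|}\otimes D$ has homotopy in degrees below $-m$, and $D[u^{-1}]=0$. Finally, $u$ acts invertibly on $F(EG_+,\uk)$.
\end{proof}

\begin{lem}\label{lem:flat}
Let $P\to D$ be a finite map of finitely generated graded-commutative $k$-algebras, and let $\mathfrak n$ be the nilradical of $D$. Suppose that $P$ and $D/\mathfrak n$ are regular domains of the same dimension, and that each $\mathfrak n^i/\mathfrak n^{i+1}$ is free over $D/\mathfrak n$. Then $D$ is projective over $P$.
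\end{lem}
\begin{proof}
The $P$-module $D/\mathfrak n$ is maximal Cohen--Macaulay, hence projective by the Auslander--Buchsbaum formula. Now filter $D$ by powers of $\mathfrak n$.
\end{proof}

\begin{lem}\label{lem:CM}
If $\cO_n^+$ is a finite algebra over a graded polynomial ring on $n$ central generators of positive degree, then it is free over that ring.
\end{lem}
\begin{proof}
It suffices to prove freeness for one such ring, since $\cO_n^+$ is then Cohen--Macaulay of dimension $n$. Choose a hyperplane of characters, which generates a subring $\cO_{n-1}^+$, and a nonzero coset $\mathcal C$ of it. For distinct $\chi,\psi\in\mathcal C$, put $\omega=\chi-\psi$. Then
\[ c_\chi c_\psi=c_\omega(c_\psi-c_\chi),\quad
a_\chi c_\psi=c_\omega(a_\psi-a_\chi)+a_\omega c_\psi,\quad
a_\chi a_\psi=a_\omega(a_\psi-a_\chi). \]
So these products vanish in $\cO_n^+\otimes_{\cO_{n-1}^+}k$. That ring is therefore spanned by $1$ and the monomials $a_\chi^ic_\chi^j$ of positive degree, with $\chi\in\mathcal C$ and $i\le1$. By \eqref{eq:series}, these elements form a basis of $\cO_n^+$ over $\cO_{n-1}^+$.

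The element $c=\sum_{\chi\in\mathcal C}c_\chi$ acts on $\cO_n^+\otimes_{\cO_{n-1}^+}k$ injectively, with finite cokernel. Thus $\cO_n^+$ is finite free over $\cO_{n-1}^+[c]$, and we conclude by induction on $n$.
\end{proof}

\end{document}
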